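\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Area}{\operatorname{Area}}

\begin{document}

\title{Distortion of torus knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The distortion of the $(2,q)$-torus knot tends to infinity with $q$, and only finitely many torus knots have distortion below any given bound. This answers a question of Pardon. The pieces of a knotted curve are controlled by folding them onto graphs whose area is bounded by Euler characteristic.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Lower bounds for the distortion of a knot are scarce, because a curve of small distortion can be arbitrarily complicated. Small distortion limits what a curve can do at one scale, but does not limit the number of scales it uses. The known arguments find many surfaces that meet the curve in few points, and then show that the knot cannot be cut up by such surfaces. They say little about knots of small bridge number, which can be cut up in this way. Here we replace the pieces by canonical objects of bounded area, and show that bounded area is not enough to span a long twist region.

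The {\em distortion} of a rectifiable simple closed curve $\gamma\subset\RR^3$ is
$$
\delta(\gamma)=\sup_{x\ne y}\frac{d_\gamma(x,y)}{|x-y|},
$$
where $d_\gamma(x,y)$ is the length of the shorter arc of $\gamma$ from $x$ to $y$. The distortion $\delta(K)$ of a tame knot type $K$ is the infimum of $\delta(\gamma)$ over the rectifiable curves of that type. Infinitely many knot types can share one bound, as is seen by tying trefoils of geometrically decreasing size in a round circle.

Gromov asked whether every knot has distortion less than $100$ \cite{Gromov}. Denne and Sullivan showed that a nontrivial knot has distortion at least $5\pi/3$ \cite{DS}. Pardon answered Gromov's question by proving that the torus knot $T_{p,q}$ satisfies $\delta(T_{p,q})\ge \min(p,q)/160$ \cite{Pardon}. Other knots of large distortion were found by Gromov and Guth, using hyperbolic branched covers \cite{GG}, and by Blair, Campisi, Taylor and Tomova, using bridge surfaces of high distance \cite{BCTT}. Each of these lower bounds is at most a constant multiple of the bridge number. Pardon raised the question of whether $\delta(T_{2,q})$ tends to infinity with $q$. Studer showed that it grows no faster than a multiple of $q/\log q$ \cite{Studer}, and we know of no earlier lower bound that grows with $q$. We show that the answer is yes.

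\begin{theorem}\label{mainthm}
There is a constant $c>0$ such that
$$
\delta(T_{p,q})\ge c\sqrt{\log q}
$$
for all coprime $p,q\ge2$. In particular $\delta(T_{2,q})\to\infty$ as $q\to\infty$, and for each $D$ only finitely many torus knots have distortion at most $D$.
\end{theorem}

The proof uses only a quotient of the knot group, and gives a more general result.

\begin{theorem}\label{general}
There is a constant $c>0$ with the following property. Let $p\ge2$ and $q\ge3$, and let
$$
\Gamma=\langle \alpha,\beta \mid \alpha^p=\beta^q=1\rangle .
$$
If the group of a knot $K$ maps onto $\Gamma$ so that a meridian goes to $\alpha\beta$, then $\delta(K)\ge c\sqrt{\log q}$.
\end{theorem}

Section~\ref{outline} explains the plan, which has a loose parallel in the work of Hass, Thompson and Thurston on stabilizing Heegaard splittings \cite{HTT}. In Section~\ref{construction} we associate a critical scale to a curve, and in Section~\ref{isop} we prove an isoperimetric inequality at that scale. Section~\ref{graphs} constructs the graphs of bounded area, and Section~\ref{colorings} uses them to bound areas from below. The two theorems are proved in Section~\ref{mainproof}. Section~\ref{examples} applies them to cables and to some hyperbolic knots.

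\section{Outline of the argument}\label{outline}

In the usual picture of $T_{2,q}$ two strands run side by side, but one must travel through $q$ half twists to get from one to the other along the knot. A curve of small distortion should not be able to do this. The difficulty is that an arbitrary curve of this knot type displays no twist region. We therefore look for the two strands in the group $\Gamma$, where their meridians appear as $\alpha\beta$ and $\beta\alpha$.

Let $\gamma$ have distortion $\delta$. Call a cube in $\RR^3$ thin if its loops do not yield this pair of elements, or any conjugate pair. Very small cubes are thin and very large ones are not, so there is a critical scale at which thinness first fails. Just below this scale the knot meets a typical cube in $O(\delta)$ arcs. We replace the contents of the cube by a graph, obtained by folding loops together until no further shortening is possible. However knotted the arcs may be, an Euler characteristic count bounds the total branching of this graph by $O(\delta)$. We regard the total branching as an area.

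The twist region appears in $\Gamma$ as a vertex of valence $q$ in the Bass--Serre tree. A collection of graphs with total area much less than $\log q$ uses too few of the directions at this vertex to distinguish $\ZZ/q$ from a torsion-free group. On such a collection we can color the meridians as though the twist region were infinitely long, so that its two strands have different colors.

A cube that just fails to be thin is covered by eight thin ones. We fold their graphs together and stop at the first moment when the two strands appear. This produces two nearby points of the knot whose meridians have different colors. The distortion bound joins these points by a short arc of the knot, and this arc gives a conjugation of area $O(\delta^2)$ between the two meridians. A conjugation of small area preserves color, so $\delta^2$ is at least a multiple of $\log q$.

\medskip
\noindent{\bf Remark.}
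In \cite{HTT} each surface in a family is deformed to a harmonic map, whose area is bounded by the Gauss--Bonnet theorem. The manifold contains a region that is long compared with this bound, and a critical member of the family is shown to need more area than it has. Our combinatorial argument resembles this scheme. Folded graphs are analogous to harmonic maps, and the twist region to the long product region. The use of an extremal box whose faces meet the knot in few points comes from Pardon \cite{Pardon}. Folding is due to Stallings \cite{Stallings}, and subgroups generated by meridians have been studied by related methods in \cite{RZ} and \cite{BJW}. The passage from $\ZZ/q$ to $\QQ$ is a rectification principle of additive number theory \cite{BLR}. Agol and Liu undo long Dehn fillings in a similar way \cite{AL}.

\section{Construction of the critical scale}\label{construction}

Fix $p\ge2$ and $q\ge3$, let $\Gamma$ be as in Theorem~\ref{general}, and set $\mu=\alpha\beta$. A {\em meridian} of $\Gamma$ is a conjugate of $\mu$. Every element of $\Gamma$ has a unique {\em normal form}, an alternating product of nontrivial powers of $\alpha$ and $\beta$, which we call its {\em syllables}. The centralizer of $\mu$ is $\langle\mu\rangle$, and $\alpha\beta$ does not commute with $\beta\alpha$.

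\medskip
\noindent{\bf Definition.}
A subgroup $H\subset\Gamma$ is {\em thin} if there is no $g\in\Gamma$ for which both $g\alpha\beta g^{-1}$ and $g\beta\alpha g^{-1}$ lie in $H$. It is {\em $m$-thin}, where $m\ge1$, if it is thin and is generated by a finite set of meridians that lie in at most $m$ conjugacy classes of $H$. The {\em area} of an element $g\in\Gamma$ is the least value of $m_1+\dots+m_n$ over all factorizations $g=g_1\cdots g_n$ in which each $g_i$ lies in an $m_i$-thin subgroup. It is infinite if there is no such factorization.
\medskip

Cyclic subgroups are thin, and $\Gamma$ itself is not. Subgroups and conjugates of thin subgroups are thin. It follows that area is subadditive, is unchanged by conjugation and inversion, and is at most one on a meridian.

Now let $K$ satisfy the hypothesis of Theorem~\ref{general}, and let $\gamma$ be a rectifiable curve of type $K$ with finite distortion $\delta$. Note that $\delta\ge1$. To be able to use general position we first pass to a polygon, which need not have the same knot type. A {\em cube} will always be an open cube with sides parallel to the coordinate axes. If $U$ is a cube and $\rho:\pi_1(\RR^3-L)\to\Gamma$ is a homomorphism, the {\em image of $U$} is the image of $\pi_1(U-L)$ in $\Gamma$. It is defined up to conjugacy.

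\begin{lemma}\label{polygon}
There are an oriented polygonal knot $L$, a number $s_0>0$ and a surjection $\rho:\pi_1(\RR^3-L)\to\Gamma$ such that
\begin{enumerate}
\item $\rho$ takes the positively oriented meridians of $L$ to meridians of $\Gamma$;
\item $d_L(x,y)\le\delta(|x-y|+s_0)$ for all $x,y\in L$;
\item every cube of side at most $s_0$ has cyclic image.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\gamma$ is tame, it is the core of a tame solid torus $N$. Choose $s_0$ so that every cube of side at most $s_0$ that meets the $s_0$-neighborhood of $\gamma$ lies in the interior of $N$. Set $\epsilon=s_0/3$. Inscribe a fine polygon in $\gamma$ and perturb its vertices slightly to make it embedded. This gives a polygon $L$ and a homeomorphism $L\to\gamma$ that moves points by less than $\epsilon$, such that each arc of $L$ is longer than its image by at most $\epsilon$. Then
$$
d_L(x,y)\le\delta(|x-y|+2\epsilon)+\epsilon,
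$$
which gives (2).

The polygon $L$ is homotopic to $\gamma$ in $N$. Hence $H_1(\partial N)\to H_1(N-L)$ is an isomorphism, and it takes the meridian of $N$ to the meridian of $L$. The composition
$$
\pi_1(N-L)\to H_1(N-L)\cong\pi_1(\partial N)
$$
is a retraction. By van Kampen's theorem it extends to a retraction of $\pi_1(\RR^3-L)$ onto the group of the exterior of $N$, which is the group of $K$. Let $\rho$ be this map followed by the given map onto $\Gamma$, and orient $L$ so that (1) holds.

A cube $U$ of side at most $s_0$ either misses $L$ or lies in $N$. In the first case its image is trivial. In the second, $\pi_1(U-L)$ is generated by meridians of $L$, and these all have the same class in $H_1(N-L)$. This gives (3).
\end{proof}

We fix $L$, $s_0$ and $\rho$ until the end of Section~\ref{mainproof}. A cube is {\em thin} if its image is thin. Define the {\em critical scale}
$$
s=\sup\{\,t:\text{every cube of side at most $t$ is thin}\,\}.
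$$
We have $s\ge s_0$ by Lemma~\ref{polygon}, and $s$ is finite because a cube containing $L$ has image $\Gamma$. Every cube of side less than $s$ is thin, and some cube of side between $s$ and $1.1s$ is not.

\section{Isoperimetric inequalities}\label{isop}

In this section we bound the area of a loop by its length, measured in units of $s$. The symbols $C_1,C_2,\dots$ denote absolute constants. We start with the standard bound on the length of $L$ in a ball.

\begin{lemma}\label{ball}
A ball of radius $R\ge s$ meets $L$ in a set of length at most $6\delta R$.
\end{lemma}

\begin{proof}
Fix a point of $L$ in the ball. By Lemma~\ref{polygon}(2), every other such point is within distance $\delta(2R+s_0)\le3\delta R$ of it along $L$.
\end{proof}

Let $U$ be a cube with a base point $z\in U-L$. A {\em meridian loop} in $U$ is a loop $\sigma\lambda\sigma^{-1}$ in $U-L$, where $\lambda$ is a small positively oriented circle around $L$ and $\sigma$ is a path from $z$ to $\lambda$. The group $\pi_1(U-L,z)$ is finitely generated, and $U$ is simply connected. So this group is generated by finitely many meridian loops. Two meridian loops that encircle the same component of $L\cap U$ are conjugate in it.

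\begin{lemma}\label{goodcube}
Every cube of side $0.6s$ lies in a cube $U$ of side at most $0.9s$ whose image is $m$-thin with $m\le40\delta$. The generating set can be taken to consist of images of meridian loops in $U$.
\end{lemma}

\begin{proof}
Let $o$ be the center of the given cube. The function $h(x)=2\|x-o\|_\infty$ is $2$-Lipschitz, and $\{h<t\}$ is the cube of side $t$ centered at $o$. For $t\le0.9s$ this cube lies in the ball of radius $s$ about $o$. By Lemma~\ref{ball} and the coarea formula,
$$
\int_{0.6s}^{0.9s}\#\bigl(L\cap h^{-1}(t)\bigr)\,dt\le12\delta s .
$$
So for some $t$ in this range the boundary of $U=\{h<t\}$ meets $L$ in at most $40\delta$ points. Then $L\cap U$ has at most $40\delta$ components. The cube $U$ is thin because $t<s$, and the lemma follows from the remarks above.
\end{proof}

The next lemma combines this with the usual estimate for an average crossing number, as in \cite{FH}.

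\begin{lemma}\label{isoperimetric}
A polygonal loop $c$ of length $\ell$ in $\RR^3-L$ satisfies
$$
\Area(\rho(c))\le C_1\,\delta\,(1+\ell/s).
$$
\end{lemma}

\begin{proof}
Divide $c$ at points $x_1,\dots,x_n$ into arcs of length at most $s/10$, where $n\le1+10\ell/s$. For almost every vector $v$ with $|v|\le s/10$, the translate $c+v$ and the segments from $x_i$ to $x_i+v$ miss $L$. Together with $c$ they form the $1$-skeleton of an annulus with $n$ cells. The boundary of each cell has diameter at most $s/5$, so by Lemma~\ref{goodcube} its image in $\Gamma$ has area at most $40\delta$. The loop $c$ is a product of conjugates of these boundaries and of $c+v$. Therefore
\begin{equation}\label{translate}
\Area(\rho(c))\le40\delta n+\Area(\rho(c+v)).
\end{equation}

Now slide $c+v$ far away in the direction of a unit vector $\omega$. For almost every $\omega$ it crosses $L$ transversely, a finite number $n(v,\omega)$ of times. So $\rho(c+v)$ is a product of $n(v,\omega)$ meridians and their inverses, and its area is at most $n(v,\omega)$. This number counts the preimages of $\omega$ under the map
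$$
c\times L\to S^2,\qquad (x,y)\mapsto\frac{y-x-v}{|y-x-v|},
$$
whose Jacobian is at most $|y-x-v|^{-2}$. The average of $|w-v|^{-2}$ over the ball $|v|\le s/10$ is at most $C_2/(s^2+|w|^2)$ for every $w\in\RR^3$. Hence the average of $n(v,\omega)$ over $v$ and $\omega$ is at most
$$
\frac{C_2}{4\pi}\int_c\int_L\frac{dy\,dx}{s^2+|y-x|^2}.
$$
Divide $\RR^3$ into the ball of radius $s$ about $x$ and the shells between radii $2^js$ and $2^{j+1}s$. By Lemma~\ref{ball} the inner integral is at most
$$
\frac{6\delta s}{s^2}+\sum_{j\ge0}\frac{6\delta\,2^{j+1}s}{4^js^2}=\frac{30\delta}{s}.
$$
Thus $n(v,\omega)\le C_3\delta\ell/s$ for some admissible $v$ and $\omega$. With (\ref{translate}) this proves the lemma.
\end{proof}

\section{Folded and bounded area graphs}\label{graphs}

This section and the next concern only the group $\Gamma$.

A {\em labelled graph} is a connected bipartite graph, with vertices of types $P$ and $Q$, together with a base edge and the following data. Each edge has a {\em position} in $\ZZ/p$ at its $P$-vertex and a position in $\ZZ/q$ at its $Q$-vertex. Only differences of positions at a common vertex matter, and we may add a constant to all the positions at one vertex. A {\em morphism} is a map of graphs that preserves the base edge, the types of vertices, and these differences.

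Paths begin and end at midpoints of edges. A path that turns from an edge $e$ to an edge $e'$ {\em reads} $\alpha^j$ if the turn is at a $P$-vertex and $\beta^j$ if it is at a $Q$-vertex, where $j$ is the position of $e'$ minus that of $e$. The element of $\Gamma$ read by a whole path depends only on its homotopy class. The loops at the base edge read a subgroup of $\Gamma$, the {\em group} of the graph. The graph is {\em folded} if the edges at each vertex have distinct positions. In a folded graph, a path without backtracking reads a normal form.

The basic example is the Bass--Serre tree $T$. Its edges are the elements $g\in\Gamma$, the edge $g$ joins the vertices $g\langle\alpha\rangle$ and $g\langle\beta\rangle$, and the base edge is $1$. The turns from $g$ to $g\alpha^j$ and from $g$ to $g\beta^j$ read $\alpha^j$ and $\beta^j$. The group $\Gamma$ acts on the left, and the meridian $u\mu u^{-1}$ translates along an axis that runs through the edges
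$$
\dots,\ u,\ u\alpha,\ u\mu,\ u\mu\alpha,\ \dots .
$$
If $Y$ is folded with group $H$, then reading paths embeds the universal cover of $Y$ in $T$ as an $H$-invariant subtree, with quotient $Y$. This subtree contains the axis of every meridian in $H$.

A {\em bigon} is an ordered pair of edges $(e,e')$ with the same endpoints, such that the turn from $e$ to $e'$ at the $P$-vertex reads $\alpha$ and the turn from $e'$ to $e$ at the $Q$-vertex reads $\beta$. We call $e$ its {\em left} edge and $e'$ its {\em right} edge. Since $q\ge3$, the pair $(e',e)$ is not also a bigon. Two bigons {\em touch} if the right edge of one is the left edge of the other. In that case there are loops at the common edge that read $\alpha\beta$ and $\beta\alpha$, so the group of the graph is not thin.

A {\em marked graph} is a finite labelled graph with a set of marked bigons such that
\begin{enumerate}
\item[(a)] attaching a disk along each marked bigon gives a simply connected complex;
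\item[(b)] every vertex of valence one lies on the base edge.
\end{enumerate}
For a meridian $\nu=u\mu u^{-1}$, take the smallest subtree of $T$ containing all the edges $\nu^j$, and let $Y_\nu$ be its quotient by $\langle\nu\rangle$. This is a folded graph with group $\langle\nu\rangle$. Its only cycle is the image of the axis of $\nu$, which is a bigon. Marking this bigon makes $Y_\nu$ a marked graph. There is a path in $Y_\nu$ from the base edge to the left edge of the bigon whose turns read the syllables of $u$.

We now describe the folding process. Write $b_1(Y)$ for the first Betti number of $Y$.

\begin{lemma}\label{fold}
Let $Y_1,\dots,Y_k$ be folded marked graphs, and let $H$ be the subgroup generated by their groups. Then there are a marked graph $Y$ with group $H$ and morphisms $Y_i\to Y$ such that
\begin{enumerate}
\item the marked bigons of $Y$ are the images of those of the $Y_i$;
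\item $b_1(Y)\le b_1(Y_1)+\dots+b_1(Y_k)$;
\item if $H$ is thin then $Y$ is folded;
\item if $H$ is not thin then two marked bigons of $Y$ touch.
\end{enumerate}
\end{lemma}

\begin{proof}
We first make an observation about a graph that satisfies (a) and in which no two marked bigons touch. Consider the equivalence relation on edges generated by declaring the two edges of each marked bigon equivalent. In a class with more than one edge, all the edges have the same endpoints, and each is either a left edge or a right edge of marked bigons, but not both. Along a chain of marked bigons, left and right edges alternate. So two edges of the same kind in a class have the same positions at both ends, and two edges of different kinds have different positions at both ends.

We claim that any two edges $e,e'$ with the same endpoints are equivalent. Orient all edges from $P$ to $Q$. By (a), the cycle $e-e'$ is an integer combination of boundaries of marked bigons. The sum of the coefficients over the class of $e$ vanishes on each such boundary. It therefore vanishes on $e-e'$, which proves the claim.

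Now identify the base edges of the $Y_i$, after shifting positions so that they agree there. The resulting graph has group $H$ and satisfies (a), (1) and (2). Suppose that it is not folded and that no two marked bigons touch. Choose distinct edges $e,e'$ with the same position at a common vertex. If their other endpoints are distinct, shift the positions at one of these so that $e$ and $e'$ agree there too, and identify $e$ with $e'$. This is a homotopy equivalence. If their other endpoints coincide, then by the observation $e$ and $e'$ already have the same position there, and we again identify them. This kills a loop that reads the identity. In both cases the quotient map is a morphism that is onto on fundamental groups. It takes bigons to bigons, and we mark the images of the marked ones. The group is unchanged, and (a), (1) and (2) persist.

Each step removes an edge. So we reach a graph $Y$ in which either two marked bigons touch, or no two touch and $Y$ is folded. The morphisms $Y_i\to Y$ are locally injective because the $Y_i$ are folded, and their images cover $Y$. A vertex of valence one in $Y$ is therefore the image of a vertex of valence one in some $Y_i$. This gives (b).

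If two marked bigons touch then $H$ is not thin. It remains to show that $H$ is thin in the other case. There $Y$ is folded, so by the observation each class with more than one edge consists of the two edges of one marked bigon. By the claim, every bigon of $Y$ is marked. Suppose that $H$ contains $g\alpha\beta g^{-1}$ and $g\beta\alpha g^{-1}$. Their axes lie in the universal cover of $Y$, and project to two bigons. The image of the edge $g$ is the left edge of the first and the right edge of the second. So two marked bigons touch, a contradiction.
\end{proof}

The next lemma assigns a graph to a thin subgroup. The size of its generating set plays no role in the conclusion.

\begin{lemma}\label{core}
Let $H$ be $m$-thin, with generating set $X$ as in the definition. Then $H$ is the group of a folded marked graph $Y_H$ with $b_1(Y_H)\le m$. For each marked bigon of $Y_H$ there are a meridian $u\mu u^{-1}\in X$ and a path, from the base edge to the left edge of the bigon, whose turns read the syllables of $u$.
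\end{lemma}

\begin{proof}
If $X$ is empty, take a single edge. Otherwise apply Lemma~\ref{fold} to the graphs $Y_\nu$ with $\nu\in X$. The result $Y_H$ is folded, and the required paths are the images of paths in the $Y_\nu$. The marked bigon coming from $\nu$ is the image of the axis of $\nu$ in $T/H$, so it depends only on the conjugacy class of $\nu$ in $H$. Thus there are at most $m$ marked bigons. By (a) they generate the first homology of $Y_H$.
\end{proof}

Define the {\em area} of a marked graph to be the sum of the valences of its vertices of valence at least three. The following is the analogue of the Gauss--Bonnet bound for a harmonic surface.

\begin{lemma}\label{gaussbonnet}
A marked graph $Y$ has area at most $6\,b_1(Y)$.
\end{lemma}

\begin{proof}
The valences $d_v$ satisfy $\sum_v(d_v-2)=2b_1(Y)-2$. By (b) at most two vertices have valence one, so the sum of $d_v-2$ over the vertices with $d_v\ge3$ is at most $2b_1(Y)$. For these vertices $d_v\le3(d_v-2)$.
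\end{proof}

\section{Colorings}\label{colorings}

A small subset of $\ZZ/q$ satisfies too few additive relations to force $1$ to have finite order. We include the standard proof.

\begin{lemma}\label{rectify}
Let $S\subset\ZZ/q$ contain $0$ and $1$, and suppose that $4^{|S|}<q$. Then there is a function $f:S\to\QQ$ with $f(1)-f(0)=1$ such that
$$
f(a)-f(b)=f(a')-f(b')
$$
whenever $a,b,a',b'\in S$ satisfy $a-b=a'-b'$.
\end{lemma}

\begin{proof}
Take a variable $y_a$ for each $a\in S$, and the linear form $y_a-y_b-y_{a'}+y_{b'}$ for each such quadruple. If there is no $f$, then $y_1-y_0$ vanishes on every rational solution of the corresponding equations. It is therefore a rational combination of $r\le|S|$ linearly independent forms from the list. By Cramer's rule $d(y_1-y_0)$ is an integer combination of them, where $d$ is a nonzero $r\times r$ minor of their coefficient matrix. The absolute values of the entries in each row sum to at most $4$, so $|d|\le4^{|S|}$. Substituting $y_a=a$ and reducing mod $q$ shows that $q$ divides $d$, a contradiction.
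\end{proof}

Given such a set $S$, define $\phi:\ZZ/q\to\QQ$ by $\phi(a-b)=f(a)-f(b)$ for $a,b\in S$, and by $\phi=0$ off the set of these differences. Then $\phi$ is well defined and odd, and $\phi(1)=1$. Define
$$
\kappa:\Gamma\to\QQ/p\ZZ
$$
by setting $\kappa(\alpha^j)=-j$ and $\kappa(\beta^j)=\phi(j)$, and adding these values over the syllables of a normal form. We have
\begin{equation}\label{kappa}
\kappa(\alpha)=-1\ne0,\qquad\text{and}\qquad \kappa(\mu^n)=0\ \text{ for all }n\in\ZZ .
\end{equation}
The function $\kappa$ depends on $S$ and need not be a homomorphism. The next two lemmas show that it acts like one wherever we please, at a cost in $|S|$ proportional to area.

\begin{lemma}\label{product}
For any $g,h\in\Gamma$ there is a set of at most three elements of $\ZZ/q$ such that $\kappa(gh)=\kappa(g)+\kappa(h)$ whenever $S$ contains this set.
\end{lemma}

\begin{proof}
To put $gh$ in normal form we cancel some pairs of inverse syllables, and then merge at most one further pair. The cancellations do not change the sum of the values of $\kappa$, since $\phi$ is odd. Neither does merging two powers of $\alpha$. If $\beta^i$ and $\beta^j$ are merged, take the set $\{0,i,i+j\}$.
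\end{proof}

Say that $S$ {\em covers} a marked graph if it contains the positions of all the edges at the $Q$-vertices of valence at least three. The number of these positions is at most the area of the graph.

\begin{lemma}\label{color}
If $S$ covers a marked graph $Y$, then each edge $e$ has a {\em color} $\chi(e)\in\QQ/p\ZZ$, such that the base edge has color zero and
$$
\chi(e')-\chi(e)=\kappa(t)
$$
for every turn from $e$ to $e'$ that reads $t$. If $Y$ is also folded, then $\kappa$ vanishes on the group of $Y$.
\end{lemma}

\begin{proof}
Give each path the weight obtained by adding the values of $\kappa$ on its turns. At any one vertex, the weights of the turns from $e$ to $e'$ and from $e'$ to $e''$ add up to the weight of the turn from $e$ to $e''$. This is clear at a $P$-vertex. At a $Q$-vertex of valence at most two it holds because $\phi$ is odd, and at the other $Q$-vertices it holds because $S$ covers $Y$. So the weight of a path depends only on its homotopy class.

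The loop around a bigon has weight $\kappa(\alpha)+\kappa(\beta)=0$. By (a), every loop has weight zero. Define $\chi(e)$ to be the weight of any path from the base edge to $e$. If $Y$ is folded, each element $h$ of its group is read in normal form by a loop, and $\kappa(h)$ is the weight of this loop.
\end{proof}

We can now show that when thin subgroups combine to form one that is not thin, two of their meridians are expensive to conjugate.

\begin{lemma}\label{lower}
Let $H_1,\dots,H_k$ be $m$-thin subgroups, with generating sets $X_1,\dots,X_k$ as in the definition. Suppose that the subgroup they generate is not thin. Then there are $\nu,\nu'\in X_1\cup\dots\cup X_k$ such that every $g\in\Gamma$ with $g\nu g^{-1}=\nu'$ satisfies
$$
9\Area(g)+6km+8\ \ge\ \log_4q .
$$
\end{lemma}

\begin{proof}
Apply Lemma~\ref{fold} to the graphs $Y_{H_i}$ of Lemma~\ref{core}. We obtain a marked graph $Y$ with $b_1(Y)\le km$ and two marked bigons $B,B'$ such that the right edge of $B$ is the left edge of $B'$. Each is the image of a marked bigon in some $Y_{H_i}$. So there are meridians
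$$
\nu=u\mu u^{-1},\qquad \nu'=u'\mu u'^{-1}
$$
in $X_1\cup\dots\cup X_k$, and paths in $Y$ from the base edge to the left edges of $B$ and $B'$ whose turns read the syllables of $u$ and of $u'$.

Suppose that $g\nu g^{-1}=\nu'$ and that $A=\Area(g)$ is finite. Write $g=g_1\cdots g_n$, where $g_j$ lies in an $m_j$-thin subgroup $G_j$ and $\sum m_j=A$. Then $n\le A$. Since $u'^{-1}gu$ commutes with $\mu$, we have
\begin{equation}\label{square}
gu=u'\mu^r
\end{equation}
for some integer $r$.

Only now do we choose $S$. Let it consist of $0$, $1$, and
\begin{enumerate}
\item the positions needed to cover $Y$;
\item the positions needed to cover each $Y_{G_j}$;
\item the sets given by Lemma~\ref{product} for the products $(g_1\cdots g_{j-1})\cdot g_j$;
\item the sets given by Lemma~\ref{product} for the products $g\cdot u$ and $u'\cdot\mu^r$.
\end{enumerate}
By Lemmas~\ref{core} and~\ref{gaussbonnet}, the first two items contribute at most $6km$ and $6A$ elements. The last two contribute at most $3A$ and $6$. Thus $|S|\le9A+6km+8$. If the inequality in the statement fails, then $4^{|S|}<q$ and $\kappa$ is defined.

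By (2) and Lemma~\ref{color} we have $\kappa(g_j)=0$ for each $j$, and so $\kappa(g)=0$ by (3). Applying $\kappa$ to (\ref{square}), and using (4) and (\ref{kappa}), we find that
$$
\kappa(u)=\kappa(u').
$$
On the other hand, by (1) and Lemma~\ref{color} the edges of $Y$ are colored, and the left edges of $B$ and $B'$ have colors $\kappa(u)$ and $\kappa(u')$. The turn from the left edge of $B$ to its right edge at the $P$-vertex reads $\alpha$, and that right edge is the left edge of $B'$. Hence
$$
\kappa(u')=\kappa(u)-1 .
$$
Since $1\ne0$ in $\QQ/p\ZZ$, this is a contradiction.
\end{proof}

\section{Joining the two strands}\label{mainproof}

We return to the polygon $L$ and compare the two estimates for area.

\begin{proof}[Proof of Theorem~\ref{general}]
Let $W$ be a cube that is not thin, with side between $s$ and $1.1s$. The eight cubes $V_1,\dots,V_8$ of side $0.6s$ in the corners of $W$ cover $W$, and their common intersection is a nonempty open set. Choose a point $z\notin L$ in this intersection, and use it as the base point for all fundamental groups. The sets $V_i-L$ and their pairwise intersections are path connected. So $\pi_1(W-L)$ is generated by the images of the groups $\pi_1(V_i-L)$.

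Enlarge each $V_i$ to a cube $U_i$ as in Lemma~\ref{goodcube}, and let $H_i$ be the image of $\pi_1(U_i-L,z)$. The subgroups $H_i$ are $m$-thin with $m\le40\delta$, and are generated by images of meridian loops. The subgroup that they generate contains the image of $W$, so it is not thin. Let $\nu$ and $\nu'$ be the meridians given by Lemma~\ref{lower}. They have the form
$$
\nu=\rho(\sigma\lambda\sigma^{-1}),\qquad \nu'=\rho(\sigma'\lambda'\sigma'^{-1}),
$$
where $\sigma\lambda\sigma^{-1}$ is a meridian loop in some $U_i$, encircling $L$ at a point $x$, and $\sigma'\lambda'\sigma'^{-1}$ is a meridian loop in some $U_j$, encircling $L$ at a point $x'$.

Each of $U_i$ and $U_j$ contains $z$ and has diameter less than $2s$. So $|x-x'|\le4s$, and Lemma~\ref{polygon}(2) gives $d_L(x,x')\le5\delta s$. We may take the circles $\lambda$ and $\lambda'$ as small as we like. Pushing the shorter arc from $x'$ to $x$ slightly off $L$, we get a polygonal path $a$ from the end of $\sigma'$ to the end of $\sigma$. It has length at most $5\delta s+s$, and $a\lambda a^{-1}$ is homotopic to $\lambda'$ in $\RR^3-L$. Therefore
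$$
g=\rho(\sigma'a\,\sigma^{-1})
$$
satisfies $g\nu g^{-1}=\nu'$.

The paths $\sigma$ and $\sigma'$ may be long. Choose polygonal paths $\tau$ in $U_i-L$ and $\tau'$ in $U_j-L$ with the same endpoints as $\sigma$ and $\sigma'$, each of length at most $2s$. Then
$$
g=\rho(\sigma'\tau'^{-1})\cdot\rho(\tau'a\,\tau^{-1})\cdot\rho(\tau\sigma^{-1}).
$$
The outer factors lie in $H_j$ and $H_i$, so each has area at most $40\delta$. The loop in the middle has length at most $5\delta s+5s\le10\delta s$. By Lemma~\ref{isoperimetric},
$$
\Area(g)\le80\delta+C_1\delta(1+10\delta)\le C_4\delta^2 .
$$
Lemma~\ref{lower} now gives
$$
\log_4q\le9C_4\delta^2+6\cdot8\cdot40\delta+8\le C_5\delta^2 .
$$
The constant $C_5$ does not depend on $p$, $q$ or $\gamma$. Taking the infimum over all curves $\gamma$ of type $K$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
Since $T_{p,q}=T_{q,p}$, we may assume that $q>p$, so that $q\ge3$. The group of $T_{p,q}$ is $\langle a,b\mid a^p=b^q\rangle$, and a meridian is $a^ib^j$, where $iq+jp=1$ \cite[Chapter 3]{BZ}. Killing the central element $a^p$ gives the free product of cyclic groups of orders $p$ and $q$. The images $\alpha$ of $a^i$ and $\beta$ of $b^j$ generate the two factors, because $i$ is prime to $p$ and $j$ is prime to $q$. The meridian maps to $\alpha\beta$, so Theorem~\ref{general} applies. A bound on the distortion thus bounds the larger of $p$ and $q$, which leaves only finitely many torus knots.
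\end{proof}

\section{Cables and hyperbolic examples}\label{examples}

Theorem~\ref{general} applies to every knot whose group maps onto the group of $T_{p,q}$ with a meridian going to a meridian. For any knot $J$, abelianizing the group of $J$ gives such a map from the group of $T_{p,q}\# J$, and also from the group of the $(p,q)$-cable of $J$. So for coprime $p,q\ge2$ these knots have distortion at least $c\sqrt{\log\max(p,q)}$, whatever the knot $J$ may be.

There are also hyperbolic examples with bridge number two. Write $[a_1,\dots,a_n]$ for the continued fraction $1/(a_1+1/(a_2+\cdots))$. A special case of a theorem of Ohtsuki, Riley and Sakuma \cite{ORS} says that the group of the two-bridge link of slope $[q,2,q,2,q]$ maps onto the group of the two-bridge link of slope $[q]$, taking meridians to meridians. For odd $q\ge3$ the second link is $T_{2,q}$, up to mirror image. The first has slope
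$$
\frac{4q^2+6q+1}{q(2q+1)(2q+3)} .
$$
The denominator is odd, so this link is a knot. The numerator is not congruent to $\pm1$ modulo the denominator, so the knot is not a torus knot, and it is hyperbolic by Menasco's theorem \cite{Menasco}. Its distortion is at least $c\sqrt{\log q}$. Distortion is therefore unbounded on hyperbolic two-bridge knots.

Our lower bound for $T_{2,q}$ is far from Studer's upper bound, and we do not determine the true rate of growth. The logarithm enters only through Lemma~\ref{rectify}. The argument also depends on having a free product as a quotient of the knot group, and it does not decide whether twist knots have unbounded distortion.

\begin{thebibliography}{99}

\bibitem{AL} I. Agol and Y. Liu, {\em Presentation length and Simon's conjecture}, J. Amer. Math. Soc. 25 (2012), 151--187.

\bibitem{BLR} Y. Bilu, V. Lev and I. Ruzsa, {\em Rectification principles in additive number theory}, Discrete Comput. Geom. 19 (1998), 343--353.

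\bibitem{BCTT} R. Blair, M. Campisi, S. Taylor and M. Tomova, {\em Distortion and the bridge distance of knots}, J. Topol. 13 (2020), 669--682.

\bibitem{BJW} M. Boileau, Y. Jang and R. Weidmann, {\em Meridional rank and bridge number for a class of links}, Pacific J. Math. 292 (2018), 61--80.

\bibitem{BZ} G. Burde and H. Zieschang, {\em Knots}, de Gruyter Studies in Mathematics 5, de Gruyter, Berlin, 1985.

\bibitem{DS} E. Denne and J. M. Sullivan, {\em The distortion of a knotted curve}, Proc. Amer. Math. Soc. 137 (2009), 1139--1148.

\bibitem{FH} M. Freedman and Z.-X. He, {\em Divergence-free fields: energy and asymptotic crossing number}, Ann. of Math. 134 (1991), 189--229.

\bibitem{Gromov} M. Gromov, {\em Filling Riemannian manifolds}, J. Differential Geom. 18 (1983), 1--147.

\bibitem{GG} M. Gromov and L. Guth, {\em Generalizations of the Kolmogorov--Barzdin embedding estimates}, Duke Math. J. 161 (2012), 2549--2603.

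\bibitem{HTT} J. Hass, A. Thompson and W. Thurston, {\em Stabilization of Heegaard splittings}, Geom. Topol. 13 (2009), 2029--2050.

\bibitem{Menasco} W. Menasco, {\em Closed incompressible surfaces in alternating knot and link complements}, Topology 23 (1984), 37--44.

\bibitem{ORS} T. Ohtsuki, R. Riley and M. Sakuma, {\em Epimorphisms between 2-bridge link groups}, Geom. Topol. Monogr. 14 (2008), 417--450.

\bibitem{Pardon} J. Pardon, {\em On the distortion of knots on embedded surfaces}, Ann. of Math. 174 (2011), 637--646.

\bibitem{RZ} M. Rost and H. Zieschang, {\em Meridional generators and plat presentations of torus links}, J. London Math. Soc. 35 (1987), 551--562.

\bibitem{Stallings} J. Stallings, {\em Topology of finite graphs}, Invent. Math. 71 (1983), 551--565.

\bibitem{Studer} L. Studer, {\em On the asymptotic distortion of torus knots}, J. Knot Theory Ramifications 24 (2015).

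\end{thebibliography}

\end{document}
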